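\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}{Claim}

\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\PGU}{\mathrm{PGU}}

\title{Superspecial Curves of Genus at Least $p(\log p)^4$ are Quotients of the Hermitian Curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
The Deligne-Lusztig curve of type ${}^2A_2$ over $\F_{p^2}$ is the Hermitian curve, and all of its quotients are superspecial. We prove a converse: for large primes $p$, every superspecial curve in characteristic $p$ of genus at least $p(\log p)^4$ is a Galois quotient of the Hermitian curve. The same holds for maximal curves over $\F_{p^2}$. This was previously known for genus above about $p^{5/3}/2$.
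\end{abstract}

\section{Introduction}

A curve of genus $g$ over $\F_{q^2}$ is \emph{maximal} if it has $q^2+1+2gq$ rational points, the most allowed by the Weil bound. The basic example is the Hermitian curve $x^{q+1}+y^{q+1}+z^{q+1}=0$, which is the Deligne-Lusztig curve of type ${}^2A_2$. Its quotients by subgroups of its automorphism group $\PGU_3(q)$ are again maximal. Kane's canonical model of this curve (\cite{Kane}) is built from a Hermitian pairing, which supplies hyperplanes having very high contact with the curve. Every maximal curve carries such a pairing (\cite{KT1}), and a central question about these curves is when it forces the curve to come from the Hermitian one.

The case where $q=p$ is prime has a second meaning. A curve over $\overline{\F}_p$ is \emph{superspecial} if its Jacobian is isomorphic to a product of supersingular elliptic curves. Maximal curves over $\F_{p^2}$ are superspecial. Conversely, Ekedahl (\cite{Ek}, proof of Theorem 1.1) showed that a superspecial curve has a model over $\F_{p^2}$ with $p^2+1\pm 2gp$ points, and the sign must be $+$ once $g>p$. He also showed that $g\leq p(p-1)/2$. In this paper we classify the superspecial curves in all but a proportion $p^{-1+o(1)}$ of this range. Let $H$ be the Hermitian curve over $\F_{p^2}$.

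\begin{thm}\label{main}
There is an absolute constant $p_0$ such that the following holds for every prime $p\geq p_0$. If $X$ is a maximal curve over $\F_{p^2}$ of genus
$$
g\geq p(\log p)^4,
$$
then $X$ is isomorphic over $\F_{p^2}$ to $H/G$ for a subgroup $G\subset\PGU_3(p)$ of order less than $p$. In particular, every superspecial curve over $\overline{\F}_p$ of genus at least $p(\log p)^4$ is such a quotient.
\end{thm}

\begin{cor}\label{genera}
At most $p^{1+o(1)}$ integers occur as the genus of a superspecial curve in characteristic $p$.
\end{cor}

The earlier results were proved for all prime powers $q$. Ihara (\cite{Ih}) showed that a maximal curve has $g\leq q(q-1)/2$, and R\"uck and Stichtenoth (\cite{RS}) showed that equality holds only for the Hermitian curve. The curves with $g>(q^2-q+4)/6$ were determined in work culminating in \cite{FGT,KT2}; see also \cite{Taf}. The closest result to ours is the recent theorem of Ma and Wang (\cite{MW}, Theorem A): for $q\geq 125$, a maximal curve with $g>(q^{5/3}-2q+q^{2/3})/2$ is a Galois quotient of the Hermitian curve. The curves of Giulietti and Korchm\'aros (\cite{GK}) show that this is sharp when $q$ is a cube, so Theorem \ref{main} does not extend to all prime powers. Ma and Wang also show (\cite{MW}, Theorem B) that a quotient of genus at least $2$ by a group of order at most $q/3$ determines the group up to conjugacy. Thus Theorem \ref{main} reduces the isomorphism problem in its range to the subgroup structure of $\PGU_3(p)$.

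Not every superspecial curve is a Galois quotient of $H$; there is an example of genus $7$ for $p=71$ (\cite{BMT}). We do not know the true threshold. Our method gives nothing when $g$ is of order $p$, and we have not tried to optimize the power of the logarithm or to compute $p_0$.

Section 2 contains background and an outline of the proof. In Section 3 we place $X$ on a surface of low degree. In Section 4 we show that a family of hyperplane sections of this surface satisfies a differential equation of a special form. In Section 5 we use this equation to cover the surface by a plane, in which we find the Hermitian curve.

\section{Preliminaries}

Section 2.1 recalls the projective model of a maximal curve, and Section 2.2 records two known inequalities. Section 2.3 describes the argument and its sources, and Section 2.4 fixes our conventions.

\subsection{Basic Theory of Maximal Curves}

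We work over $\F=\overline{\F}_p$ with $p>3$, and put $d=p+1$. Let $X$ be a maximal curve over $\F_{p^2}$ of genus $g\geq 2$, and let $X'$ be its conjugate over $\F_p$. We write $\sigma$ for both of the Frobenius maps $X\to X'$ and $X'\to X$ of degree $p$. Maximality means that $\sigma^2$ acts on the Jacobian as $-p$. Equivalently, the class $L$ of the divisor $px+\sigma^2x$ does not depend on $x\in X$. Let $L'$ be the corresponding class on $X'$.

In $X\times X'$ consider the curves
$$
\Gamma=\{(x,\sigma x)\},\qquad \Gamma'=\{(\sigma y,y)\}.
$$
They meet transversally, once for each rational point of $X$, and so in
\begin{equation}\label{count}
N=p(2g-2)+d^2
\end{equation}
points. By the seesaw principle, $\Gamma+\Gamma'$ is the divisor of some $h\in H^0(L)\otimes H^0(L')$. Let $V\subset H^0(L)$ and $V'\subset H^0(L')$ be the smallest subspaces with $h\in V\otimes V'$. Then $V$ is spanned by the sections $h(-,\sigma x)$, whose divisors are $px+\sigma^2x$. The space $V'$ is the conjugate of $V$, and $h$ is a perfect pairing between $V^*$ and $V'^*$. The first part of the next lemma is from \cite{KT1}.

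\begin{lem}\label{basic}
\begin{enumerate}
\item $V$ embeds $X$ in $\PP(V^*)$ as a curve of degree $d$.
\item If $\dim V=3$, then $X\cong H$ over $\F_{p^2}$.
\item If $\dim V>3$, then the monodromy group of the generic hyperplane section of $X$ is the symmetric group on $d$ letters.
\end{enumerate}
\end{lem}
\begin{proof}
The section $h(x,-)$ is nonzero and its divisor determines $x$, so $V$ has no base points and separates points. If $x$ is not rational and $\sigma y=x$, then $h(-,y)$ vanishes simply at $x$. If $x$ is rational, then the derivative of $h(-,y)$ with respect to $y$ does so, since $\Gamma$ and $\Gamma'$ are tangent there to the two coordinate directions. This proves (1). In case (2), $X$ is a smooth plane curve of genus $p(p-1)/2$, and we apply \cite{RS}.

At a general point, the vanishing orders of $V$ include $0,1,p$, and they do not include $p+1$. So in case (3) there is an order strictly between $1$ and $p$. Every integer from $0$ up to an order smaller than $p$ is again an order (\cite{SV}, Corollary 1.9), so $2$ is an order. Since $p$ is odd, $X$ is then reflexive (\cite{HK}), and reflexive curves have symmetric monodromy (\cite{BH}).
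\end{proof}

\subsection{Two Inequalities}

The first is a standard use of the Wronskian; compare \cite{SV,JP}.

\begin{lem}\label{wronskian}
Let $M$ be a line bundle on $X$ or $X'$, and let $E\subset\sigma_*M$ be a subsheaf of rank $r$. Then
$$
p\deg E\leq r\deg M+r(r-1)(g-1).
$$
\end{lem}
\begin{proof}
Functions that are linearly independent over the field of $p^{th}$ powers have nonzero Wronskian. So the Wronskian is a nonzero map $\sigma^*\det E\to M^r\otimes\omega^{r(r-1)/2}$, where $\omega$ is the canonical bundle.
\end{proof}

\begin{lem}\label{green}
Let $A$ be a commutative graded algebra over an infinite field, finitely generated in degree $1$. If $\dim A_t<\binom{2t}{t}$, then $A_t=v_1A_{t-1}+\cdots+v_tA_{t-1}$ for general $v_1,\ldots,v_t\in A_1$.
\end{lem}
\begin{proof}
Write $\dim A_t=\sum_{i=1}^t\binom{c_i}{i}$ with $c_t>\cdots>c_1\geq 0$. Green's restriction theorem (\cite{Green}) says that $\dim (A/vA)_t\leq\sum\binom{c_i-1}{i}$ for general $v\in A_1$, where terms with $c_i\leq i$ are zero. Hence a bound $\dim A_t<\binom{t+r}{t}$ with $r\geq 1$ gives $\dim(A/vA)_t<\binom{t+r-1}{t}$. Apply this $t$ times.
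\end{proof}

\subsection{Basic Techniques}

The curve $H/G$ lies on the surface $\PP^2/G$, and the images of lines form a two-parameter family of hyperplane sections of this surface. We recover this picture from $X$. Ma and Wang follow the same overall plan in \cite{MW}. They obtain the surface from genus bounds for space curves, and then identify the hyperplane sections by height estimates, in a range where the degree of the surface is at most about $q^{1/3}$. Our surface may have degree $p^{1-o(1)}$, and both steps need different arguments.

To find the surface, we use Lemma \ref{wronskian} to show that $h^0(L^j)$ grows essentially as fast as Castelnuovo's bound permits. It follows that a hyperplane section of $X$ has nearly linear Hilbert function. We then show that such a set of points lies on a curve of low degree. This auxiliary statement is a weak form of a conjecture of Eisenbud and Harris (\cite{EH,Pet}), and is analogous to Freiman's theorem (see \cite{CZ}). We prove it by counting components. The use of commuting operators in that proof is borrowed from the flat extension method for moment matrices (\cite{CF}).

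A second application of Lemma \ref{wronskian}, now using the $N$ rational points, shows that the two-parameter family satisfies an equation $\nu''=\Phi(\xi,\nu,\nu')$ with $\Phi$ cubic in $\nu'$. So does the dual family. Over $\mathbb{C}$, a classical theorem (see \cite{Cartan}) says that such a family is locally the family of lines in a plane. We prove the global version in characteristic $p$ that we need.

\subsection{Notes}

From now on $p$ is large and $g\geq p(\log p)^4$. Asymptotic notation refers to $p\to\infty$ and is uniform in $X$. By Lemma \ref{basic} we may assume that $\dim V>3$. We put
$$
\mu=\frac{pd}{2g-2},\qquad k=\lceil(\log p)^{1/3}\rceil,\qquad t=\lceil\log_2 d\rceil+1.
$$
By Ihara's bound, $1<\mu<p$. For subspaces $A,A'$ of a ring, $AA'$ denotes the span of the products, and powers of subspaces are meant in this sense. The space $\PP(A)$ parametrizes the lines in $A$.

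\section{The Surface Associated to $X$}

\subsection{The Growth of the Section Ring}

Let $R_j=H^0(X,L^j)$, $a_j=\dim R_j$ and $\delta_j=a_j-a_{j-1}$. Let $\Omega$ be an algebraic closure of the function field of $V$, let $\ell\in V\otimes\Omega$ be the generic element, and let $\Sigma\subset X(\Omega)$ be its set of $d$ zeros. Fix a nonzero $\ell_0\in V$. Evaluating $f/\ell_0^j$ maps $R_j\otimes\Omega$ onto a subspace $U_j$ of the ring $\Omega^\Sigma$. We have $1\in U_j$, $U_iU_j\subset U_{i+j}$ and $\dim U_j=\delta_j$.

The automorphisms of $\Omega$ over the function field of $V$, which we call the Galois group, preserve each $U_j$. By Lemma \ref{basic} they induce every permutation of $\Sigma$. So for a Galois-stable subspace $A$, any $\dim A$ points of $\Sigma$ impose independent conditions on $A$. As usual this gives
\begin{equation}\label{CD}
\dim AA'\geq\min(d,\ \dim A+\dim A'-1)
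\end{equation}
for nonzero stable $A,A'$. The same holds on the complement of a subset $Z\subset\Sigma$, with $d-|Z|$ in place of $d$, for spaces preserved by the stabilizer of $Z$.

\begin{lem}\label{growth}
Uniformly for $k\leq j\leq(\log p)^2$, we have $\delta_j\sim\mu j$ and $a_j\sim\mu j^2/2$.
\end{lem}
\begin{proof}
Let $1\leq j\leq(\log p)^2$. By Equation \ref{CD}, $\delta_i\geq\min(d,\lfloor i/j\rfloor(\delta_j-1)+1)$. Riemann-Roch then gives
$$
g=\sum_{i\geq 1}(d-\delta_i)\leq j\left(p+\frac{p^2}{2(\delta_j-1)}\right).
$$
Since $jp=o(g)$, we get $\delta_j\leq 1+(1+o(1))\mu j$. This proves both upper bounds.

For the lower bounds, multiplication by $h$ makes $R_{j-1}\otimes L'^{-1}$ a subbundle of $R_j\otimes\Oh_{X'}$. The quotient $E$ has rank $\delta_j$ and degree $da_{j-1}$. The fiber of $\sigma_*L^j$ at $\sigma x$ is the restriction of $L^j$ to the divisor $px$, so evaluation gives a map $E\to\sigma_*L^j$. Since $jd\leq g-1$ we have $H^1(L^{j-1})\neq 0$. So for general $x$,
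$$
h^0(L^j(-px))=h^0(L^{j-1}(\sigma^2x))=a_{j-1}.
$$
Thus $E\to\sigma_*L^j$ is injective, and Lemma \ref{wronskian} gives $pda_{j-1}\leq\delta_j^2(g-1)$.

Put $b_j=\sqrt{2a_j/\mu}$. The last inequality says that $\delta_j\geq\mu b_{j-1}$, and hence
$$
b_j^2\geq b_{j-1}^2+2b_{j-1}.
$$
As $b_0\geq 1/p$ and $b_j\geq\sqrt{2b_{j-1}}$, we reach $b_j\geq 1$ in $O(\log\log p)$ steps. Also $b_j\geq b_{j-1}+1-1/(b_{j-1}+1)$. Therefore $b_j\geq j-O(\log j+\log\log p)$, which is $(1-o(1))j$ for $j\geq k-1$.
\end{proof}

\subsection{The Curve Through a Hyperplane Section}

Let $U=U_k$, $n=\dim U$ and $m_j=\dim U^j$. By Lemma \ref{growth}, $n\sim\mu k$ tends to infinity, and
\begin{equation}\label{sizes}
m_j\leq 1.01jn\quad(1\leq j\leq 20t),\qquad d/n\geq(\log p)^{11/3}>(60t)^{3.5}.
\end{equation}
Regard $\Sigma$ as a subset of $\PP(U^*)$, and let $B$ be the scheme cut out by the cubics containing it. It lies on all of the quadrics containing $\Sigma$ as well. We show in several steps that $\Sigma$ lies on a curve of low degree in $B$.

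Let $z=\lceil 0.9n\rceil$. For $Z\subset\Sigma$, write $A(-Z)$ for the elements of $A$ that vanish on $Z$. In the first three claims, $Z$ is any set of $z$ points of $\Sigma$, and $W=U(-Z)$. For $P\in Z$, choose $e_P\in U$ equal to $1$ at $P$ and to $0$ on the rest of $Z$.

\begin{claim}\label{span}
We have $WU=U^2(-Z)$. Consequently $U^i/WU^{i-1}=\Omega^Z$ for all $i\geq 1$, and the span of $Z$ meets $B$ in exactly the reduced scheme $Z$.
\end{claim}
\begin{proof}
For a set $Z_1$ of $i<n$ points, the codimension $c(i)$ of $U(-Z_1)U$ in $U^2$ depends only on $i$. For two further points $P,Q$, the spaces $U(-Z_1-P)U$ and $U(-Z_1-Q)U$ have sum $U(-Z_1)U$, and both contain $U(-Z_1-P-Q)U$. So $c$ is convex. Also $c(0)=0$ and $c(i)\geq i$. If $c(z)>z$, then all later increments are at least $2$, and $c(n-1)\geq 2n-z-1$. But $U(-Z_1)$ is a line when $i=n-1$, so $c(n-1)=m_2-n\leq 1.02n$. This is a contradiction, so $c(z)=z$.

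In particular $WU$ contains $e_P^2-e_P$, and $e_Pe_Q$ for $P\neq Q$. This gives the other assertions.
\end{proof}

\begin{claim}\label{tangent}
For $P\in Z$, the image of $We_P$ in $WU^2/W^2U$ has dimension at most $1$. So does the tangent space of $B$ at $P$.
\end{claim}
\begin{proof}
The dimension $\tau$ of this image is the same for all $P\in Z$. If $w_P\in W$ and $\sum w_Pe_P\in W^2$, then multiplying by $e_P$ shows that $w_Pe_P\in W^2U$. Hence, by Claim \ref{span} and Equation \ref{CD},
$$
z\tau\leq\dim WU/W^2\leq(2.02n-z)-(2(n-z)-1)<2z.
$$

A tangent vector to $B$ at $P$ gives a functional $D$ on $U^3$ that satisfies the Leibniz rule at $P$. It kills $W^2U$, and $D(we_P)=D(w)$ for $w\in W$. So $D|_W$ lies in a space of dimension at most $\tau$. If $D|_W=0$, then $D$ kills $WU$. Applying it to $e_P^2-e_P$ and to $e_Pe_Q$ then shows that $D=0$.
\end{proof}

For $v=(v_1,\ldots,v_t)\in U^t$, write $(v)$ for the span of the $v_a$, and put $M_i(v)=U^i/(v)U^{i-1}$.

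\begin{claim}\label{generate}
For general $v\in W^t$ we have $M_i(v)=\Omega^Z$ for all $i>t$.
\end{claim}
\begin{proof}
The images of the $We_P$ span $WU^2/W^2U$. So by Claim \ref{tangent}, $WU^2\subset W^2U+v_1U^2$. Applying this repeatedly gives $WU^{i-1}\subset W^{i-1}U+v_1U^{i-1}$. Since $\dim W^t\leq d<\binom{2t}{t}$, Lemma \ref{green} for $\bigoplus W^j$ gives $W^t=(v)W^{t-1}$. Hence $WU^{i-1}=(v)U^{i-1}$, and we apply Claim \ref{span}.
\end{proof}

By Equation \ref{sizes}, there is a $b$ with $t+5\leq b\leq 20t$ for which $r=m_b-m_{b-1}$ is at most $1.07n$. Consider the closed set
$$
\Y\subset\PP(U)\times\PP((U^b)^*)\times\PP(U^{\oplus(t-1)})
$$
of triples $(v_1,\lambda,(v_2,\ldots,v_t))$ such that $\lambda$ vanishes on $(v)U^{b-1}$.

\begin{claim}\label{components}
$\Y$ has fewer than $\binom{d}{z}$ irreducible components.
\end{claim}
\begin{proof}
A nonzero $v_1\in U$ has fewer than $n$ zeros on $\Sigma$, and $m_{b-1}\leq d-n$. So multiplication by $v_1$ is injective on $U^{b-1}$. The $m_{b-1}$ bilinear equations $\lambda(v_1U^{b-1})=0$ therefore define a smooth irreducible variety $\Y_0$ of dimension $tn+r-3$. Let $\alpha,\beta,\gamma$ be the hyperplane classes of the three factors. The degree of $\Y_0$ in the Segre embedding is
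$$
(\alpha+\beta)^{m_{b-1}}(\alpha+\beta+\gamma)^{tn+r-3}=\binom{tn+r-3}{n+r-2}\binom{m_b+n-2}{n-1}.
$$
Using $\binom{x}{y}\leq(ex/y)^y$, this is at most $(2t)^{2.07n}(60t)^n$. Since $\Y$ is a linear section of $\Y_0$, it has at most this many components (\cite{Fulton}, Example 8.3.6). On the other hand, $\binom dz\geq(d/n)^z>(60t)^{3.15n}$.
\end{proof}

\begin{claim}\label{curve}
$\Sigma$ lies on a single irreducible component $C$ of $B$. This is a Galois-stable curve, smooth at the points of $\Sigma$.
\end{claim}
\begin{proof}
Each set $Z$ of $z$ points gives a point $y_Z\in\Y$: take $v$ general in $U(-Z)^t$, and let $\lambda$ be the sum of the evaluations at the points of $Z$. By Claim \ref{components}, there are $Z\neq Z'$ such that $y_Z$ and $y_{Z'}$ lie on the same irreducible component. Let $\Y_1$ be the open subset of this component on which
\begin{itemize}
\item $U\to M_i(v)$ is surjective and $\dim M_i(v)\leq z$, for $t+1\leq i\leq t+4$;
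\item the form $(u,u')\mapsto\lambda(uu')$ on $U$ has rank at least $z$.
\end{itemize}
It contains both points by Claim \ref{generate}. Since $t+4<b$, the form factors through $M_i(v)\times U$. So on $\Y_1$ these four spaces $M_i$ are vector bundles of rank $z$, and the inclusions $U^i\subset U^{i+1}$ induce isomorphisms between them.

Multiplication by $u\in U$ now defines an endomorphism $T_u$ of $M_{t+1}\cong M_{t+2}$. A product of at most three of these operators is induced by multiplication by the corresponding product in $U^3$. So they commute, $T_1$ is the identity, and they satisfy the cubic equations of $B$. At $y_Z$ their joint eigenvalues are the $z$ distinct points of $Z$, and similarly at $y_{Z'}$. After shrinking $\Y_1$ around these two points, the joint eigenvalues form a finite \'etale cover of $\Y_1$ with a morphism to $B$.

Every irreducible component of this cover surjects onto $\Y_1$. Hence a point of $Z\setminus Z'$ lies on an irreducible subset of $B$ together with some point of $Z'$. By symmetry, any two points of $\Sigma$ lie on a common irreducible component of $B$. By Claim \ref{tangent}, $B$ is then a smooth curve at each point of $\Sigma$, and so these components all coincide.
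\end{proof}

\begin{claim}\label{degree}
$C$ has degree at most $2n$ and geometric genus at most $n$.
\end{claim}
\begin{proof}
By Claim \ref{span} and semicontinuity, the span of at most $z$ general points of $C$ contains no further point of $C$. So any $z+1$ points of a general hyperplane section are independent, and any $2z+1$ of them impose independent conditions on quadrics. But the whole section imposes at most $m_2-n\leq 1.02n$ conditions on quadrics. Hence $\deg C\leq 1.02n$, and the section imposes independent conditions in every degree greater than $1$. Castelnuovo's argument now bounds the arithmetic genus by $\deg C-(n-1)$.
\end{proof}

\subsection{The Surface}

\begin{prop}\label{surface}
$X$ lies on an irreducible surface $S_0\subset\PP(V^*)$ of degree $s\leq 2n$. Let $S$ be the minimal resolution of its normalization. Then $X$ lifts isomorphically to $S$, and a general hyperplane pulls back to a smooth irreducible curve on $S$ of genus at most $n$.
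\end{prop}
\begin{proof}
We have $C\subset\PP(U^*)\subset\PP(R_k^*)_\Omega$. Let $S_1\subset\PP(R_k^*)$ be the smallest subvariety defined over $\F$ that contains $C$. It is irreducible, and it contains $X$ because the points of $\Sigma$ are generic points of $X$. A form of degree $8$ that vanishes on $X$ vanishes on $C$, since $8\deg C<d$. So the Hilbert function of $S_1$ in degree $8$ is at most $a_{8k}\sim 64a_k$. If $\dim S_1\geq 3$, then cutting by three general hyperplanes shows that this value is at least $\binom{10}{3}(a_k-3)\sim 120a_k$. Thus $\dim S_1\leq 2$.

Project using $\ell_0^{k-1}V\subset R_k$, and let $S_0\subset\PP(V^*)$ be the closure of the image of $S_1$. The image of $C$ contains $\Sigma$ and lies in the generic hyperplane $\ell=0$. So $S_0$ is a surface, and by Bertini's theorem the image of $C$ is dense in its generic hyperplane section. Claim \ref{degree} now bounds $s$ and the geometric genus of that section.

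A curve on $S$ that is not contracted has degree at most $s$ over its image in $S_0$, as one sees from a finite projection $S_0\to\PP^2$. Since $s<p$, it is separable over its image. So the differential of $S\to\PP(V^*)$ vanishes only over a finite set, and it has rank $2$ outside a curve. The usual dimension count shows that a general hyperplane has smooth pullback.

Let $E\subset S_\Omega$ be the pullback of $\ell=0$. The rational map from $C$ to $E$ is Galois-equivariant and is defined along $\Sigma$. So $\Sigma$ lifts to a Galois orbit of $d$ points of $E$. These lie on an irreducible curve $\tilde X\subset S$ that maps separably onto $X$, say with degree $e$. The set $\tilde X\cap E$ is a single orbit of $ed$ points, so $e=1$. As $X$ is smooth, $\tilde X\cong X$.
\end{proof}

\subsection{Divisors of Note}

Let $S'\supset X'$ be the conjugate of $S\supset X$. We keep the names $L,L'$ for the hyperplane classes on $S,S'$, and write $K$ for the canonical class of $S$. Thus
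$$
L^2=s\leq 2n=o(p),\qquad L\cdot X=d,\qquad K\cdot L\leq 2n-s.
$$
Let $I\subset S\times S'$ be the divisor $h=0$. It is flat over both factors, and its fibers are hyperplane sections $C_y\subset S$ and $C'_x\subset S'$. Let $T=I\cap(X\times S')$. The situation is symmetric, so each statement below also holds with $S$ and $S'$ exchanged.

\begin{lem}\label{integral}
$T$ and $I$ are integral, and the generic fibers of $T\to X$ and $I\to S$ are geometrically integral.
\end{lem}
\begin{proof}
$T$ is finite and flat over $S'$, and restricts to $\Gamma+\Gamma'$ over $X'$. If it were not integral, one of its components would restrict to $\Gamma'$, and so would be the graph of a surjection $S'\to X$. A general hyperplane section would then cover $X$, which is impossible as $n<g$. The generic fiber of $T\to X$ has the smooth rational point $\sigma x$, where it meets $X'$ transversally. So it is geometrically integral. The statements about $I$ follow by flatness.
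\end{proof}

\begin{lem}\label{canonical}
$K\cdot X\leq 100kd$.
\end{lem}
\begin{proof}
On $T$, the derivative of $h$ along $X$ is a section of $\omega_X\otimes L\otimes L'$. It vanishes on $\Gamma$ but not on $\Gamma'$. Intersecting its divisor with the nef class $L'$ gives $pd\leq s(2g-2+2d)$. So $s\geq\mu/2$.

The class $A=K+3L$ is nef. Indeed, by the cone theorem (\cite{Mori}) it suffices to test it on curves with $-3\leq K\cdot E<0$, and these have $L\cdot E\geq 1$ because the resolution is minimal. Since $(A+X)\cdot X=2g-2+3d>0$, the class $A+X$ is also nef. For nef classes $A,A_1$, the Hodge index theorem gives $(A\cdot A_1)L^2\leq 2(A\cdot L)(A_1\cdot L)$. Now $A\cdot L\leq 6n\leq d$ and $n\leq 2\mu k$, so
$$
K\cdot X\leq A\cdot(A+X)\leq\frac{24nd}{s}\leq 96kd.\qedhere
$$
\end{proof}

\section{The Differential Equation Associated to $X$}

\subsection{A Bundle of Rank Five}

For a function $f$ of local coordinates $\xi,\nu$ on $S$, put
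$$
Q(f)=f_\nu^2f_{\xi\xi}-2f_\xi f_\nu f_{\xi\nu}+f_\xi^2f_{\nu\nu},\qquad
J(f)=(Q(f),\ f_\xi^3,\ f_\xi^2f_\nu,\ f_\xi f_\nu^2,\ f_\nu^3).
$$
Along the curve $f=0$ we have $\nu'=-f_\xi/f_\nu$ and $\nu''=-Q(f)/f_\nu^3$. At a zero of $f$, the vector $J(f)$ depends only on the $2$-jet of $f$, and $J(uf)=u^3J(f)$ for every function $u$. A change of coordinates multiplies $Q(f)$ by the square of the Jacobian and adds a cubic form in $f_\xi,f_\nu$. These rules define a vector bundle $\G$ of rank $5$ on $S$, with determinant $2K+6K=8K$. For a section $f$ of a line bundle $M$, $J(f)$ is a section of $\G\otimes M^3$ over the zero scheme of $f$.

In particular, differentiating $h$ along $S$ gives a section $J(h)$ of $\G\otimes L^3\otimes L'^3$ on $I$.

\subsection{The Equation}

\begin{claim}\label{onT}
On $T$, the five components of $J(h)$ are linearly dependent over $\F(X)$.
\end{claim}
\begin{proof}
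Let $f$ be the section of $\Oh_S(X)$ that defines $X$. Since $X$ is smooth, $J(f)$ is a surjection $\G^*|_X\to\Oh_X(3X)$. Let $E$ be its kernel tensored with $L^{-3}$. Then $E$ has rank $4$, and by adjunction
$$
\deg E=-8K\cdot X-3X^2-12d=-3(2g-2)-5K\cdot X-12d.
$$
Pairing with $J(h)$ sends local sections of $E$ to sections of $L'^3$ on $T$. These vanish on $\Gamma$. Indeed, $h(-,\sigma x)$ vanishes to order at least $3$ along $X$ at $x$, so its $2$-jet at $x$ is that of a multiple of $f$.

Now restrict these sections to $\Gamma'\cong X'$, which maps to $X$ by $\sigma$. They vanish on the divisor $\Gamma\cap\Gamma'$ of degree $N$, so we get a map
$$
E\to\sigma_*\bigl(L'^3(-\Gamma\cap\Gamma')\bigr).
$$
If it were injective, Lemma \ref{wronskian} would give $p\deg E\leq 4(3d-N)+6(2g-2)$. By Equation \ref{count} and Lemma \ref{canonical}, this implies
$$
(p-6)(2g-2)\leq p(5K\cdot X+12d)\leq 512pkd,
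$$
which is false. So some nonzero rational section of $E$ gives a section of $L'^3$ that vanishes on $\Gamma'$. On the generic fiber of $T\to X$, which is integral, $\Gamma'$ is a point of degree $p$, while $L'^3$ has degree $3s<p$. So this section is zero.
\end{proof}

\begin{claim}\label{onI}
On $I$, the five components of $J(h)$ are linearly dependent over $\F(S)$.
\end{claim}
\begin{proof}
Let $I_5\subset S\times(S')^5$ be the fiber product of five copies of $I$ over $S$, and let $L'_j$ be the pullback of $L'$ from the $j^{th}$ factor. By Lemma \ref{integral}, $I_5$ is integral, and so is the inverse image of $X$ in it. The determinant of the five copies of $J(h)$ is a section of $8K+15L+3\sum L'_j$. By Claim \ref{onT} it vanishes over $X$. If it is not identically zero, then $8K+15L-X+3\sum L'_j$ is effective on $I_5$. The class of $I_5$ is $\prod(L+L'_j)$, so intersecting with the nef classes $L,L'_1,\ldots,L'_5$ gives
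$$
(8K\cdot L+15s-d)s^5+15s^6\geq 0.
$$
Then $d\leq 76n$, contrary to Equation \ref{sizes}. So the determinant vanishes, which proves the claim.
\end{proof}

\begin{prop}\label{ode}
On $I$, $Q(h)$ is a cubic form in $h_\xi,h_\nu$ with coefficients in $\F(S)$. The rational map from $I$ to the projectivized tangent bundle of $S$, sending $(x,y)$ to the tangent direction of $C_y$ at $x$, is birational.
\end{prop}
\begin{proof}
A power series solution of a regular equation $\nu'=\Phi(\xi,\nu)$ or $\nu''=\Phi(\xi,\nu,\nu')$ is determined modulo $\xi^p$ by its initial conditions. For $y$ in a dense open subset of $S'$, the curves $C_y$ are integral and distinct, and two of them have intersection number $s<p$. So no two of them solve the same regular initial value problem.

It follows first that the slope $h_\xi/h_\nu$ does not lie in $\F(S)$. By Lemma \ref{integral} it is transcendental over $\F(S)$. So the relation of Claim \ref{onI} involves $Q(h)$, and the curves $C_y$ satisfy an equation $\nu''=\Phi(\xi,\nu,\nu')$ with $\Phi$ of degree at most $3$ in $\nu'$. It follows next that the map in question is generically injective. Its degree is the degree of $h_\xi/h_\nu$ on $C'_x$, which is at most $s<p$. So it is separable, and hence birational.
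\end{proof}

\section{The Plane Associated to $X$}

\subsection{The Two Families of Rational Curves}

Choose dense open sets $O\subset S$ and $O'\subset S'$ carrying local coordinates, on which the coefficients in Proposition \ref{ode} and in its mirror image are regular. Let $\Pc\to O$ and $\Pc'\to O'$ be the projectivized tangent bundles, with fibers $\Pc_x$ and $\Pc'_y$. Both are birational to $I$. After shrinking $O$ and $O'$, we therefore have morphisms
$$
\phi:\Pc'\to S,\qquad\phi':\Pc\to S',
$$
which map $\Pc'_y$ birationally onto $C_y$, and $\Pc_x$ birationally onto $C'_x$.

Near any point of $\Pc'$, the differential equation of the curves $C'_x$ defines a regular vector field $D=\partial_\xi+u\partial_\nu+\Phi(\xi,\nu,u)\partial_u$. Here $\xi,\nu$ are the coordinates on $O'$, ordered so that the slope $u$ is finite. This field is tangent to the fibers of $\phi$. At a point $w'\in\Pc'$ it projects to a nonzero tangent vector of $O'$ in the direction $w'$.

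\begin{claim}\label{local}
After shrinking $O'$, every point of $\Pc'$ has formal coordinates $a,b,c$ such that $\phi$ depends only on $a,b$, and $Da=Db=0$.
\end{claim}
\begin{proof}
This is clear where $\phi$ is smooth. As we may shrink $O'$, it remains to treat a general point of a surface $B_1\subset\Pc'$ that dominates $O'$ and along which $\phi$ is not smooth. The generic fiber of $\phi$ is a regular curve birational to $\PP^1$ over $\F(S)$, so it is smooth. Hence $B_1$ does not dominate $S$. Its image is not a point, as the $C_y$ have no common point. So its image is a curve, which we write locally as $m=0$ in coordinates $a,m$ on $S$.

Let $e$ be the order of $\phi^*m$ along $B_1$. The fiber of $\phi$ through a general point of $B_1$ has multiplicity at least $e$ there, and at least $p$ if $da$ vanishes on $B_1$. On the other hand, this multiplicity is at most $s$. To see this, cut by the inverse image of a general hyperplane section of $S'$. This is a smooth surface of degree $s$ over $S$, and it meets that component of the fiber in isolated points. Since $s<p$, we conclude that $p\nmid e$ and that $da\neq 0$ on $B_1$. So we may take $b=(\phi^*m)^{1/e}$.
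\end{proof}

We shrink $O$ in the same way. Let $\Xi\subset\Pc'\times\Pc$ be the divisor $h(\phi(w'),\phi'(w))=0$. Its fiber $\Xi_{y,x}\subset\Pc'_y\times\Pc_x$ is a curve of bidegree $(s,s)$ in $\PP^1\times\PP^1$.

\begin{claim}\label{oneone}
For general $(y,x)\in O'\times O$, the divisor $\Xi_{y,x}$ contains a divisor of bidegree $(1,1)$.
\end{claim}
\begin{proof}
Let $(x_0,y_0)$ be a general point of $I$, and let $w_0\in\Pc$ and $w_0'\in\Pc'$ be the corresponding points. The fiber $\Xi_{y_0,x_0}$ contains
$$
\Theta=(\Pc'_{y_0}\times\{w_0\})\cup(\{w_0'\}\times\Pc_{x_0}).
$$
We first show that at every point of $\Theta$, the divisor $\Xi$ has a smooth formal branch whose scheme-theoretic fiber over $(y_0,x_0)$ is the germ of $\Theta$.

At $(w_0',w_0)$, the divisor $\Xi$ is itself smooth. The curve $\phi'(\Pc_{x_0})$ has direction $w_0'$ at $y_0$, while $C'_{\phi(w')}$ has direction $w'$ there. So the equation of the fiber has nonzero mixed second derivative, and the fiber is $\Theta$ near this point.

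Now consider $(w',w_0)$ with $w'\neq w_0'$. Take pairs $(w'_1,w'_2)$ in the formal neighborhood of $w'$ that have the same coordinates $a,b$ from Claim \ref{local}, and send such a pair to $(w'_1,y_2)$, where $y_2\in O'$ lies under $w'_2$. Since $D$ is not vertical, this is an immersion. Its image is a smooth hypersurface in the formal neighborhood of $(w',y_0)$ in $\Pc'\times O'$. On it $h(\phi(w'_1),y_2)=0$, because $\phi(w'_1)=\phi(w'_2)$. It contains the germ of $\Pc'_{y_0}\times\{y_0\}$, and its fiber over $w'$ is a smooth curve through $y_0$ with direction $w'$. That curve is transversal to $\phi'(\Pc_{x_0})$. So pulling the hypersurface back by $\phi'$ gives the required branch. The other component of $\Theta$ is treated symmetrically.

Let $\tilde\Xi$ be the normalization of $\Xi_{\mathrm{red}}$. Since $\Xi$ is smooth at the node and at the generic points of $\Theta$, the curve $\Theta$ lifts to $\tilde\Xi$. Along the lift, the completed local rings of $\tilde\Xi$ are those of the branches above. Thus $\Theta$ is a connected component of the scheme-theoretic fiber of the proper map $\tilde\Xi\to O'\times O$, and this map is flat along $\Theta$. Over the completed local ring at $(y_0,x_0)$, the scheme $\tilde\Xi$ therefore has a connected component that is flat and proper with special fiber $\Theta$. The image of its generic fiber has bidegree $(1,1)$.
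\end{proof}

\begin{claim}\label{split}
For general $(y,x)$, $\Xi_{y,x}$ is the union of the graphs of $s$ distinct isomorphisms $\Pc'_y\to\Pc_x$.
\end{claim}
\begin{proof}
It contains no fiber of either projection. For if it contained $\{w'\}\times\Pc_x$, then $C'_{\phi(w')}$ would equal $C'_x$, whereas only the first of these passes through $y$. Over a product of dense open subsets of $S$ and $S'$, the map $\phi\times\phi'$ is flat with geometrically integral fibers. So the part of $\Xi$ over this product is integral, and by the previous remark it is dense in the generic fiber of $\Xi$. The geometric components of the generic fiber are therefore conjugate, and they are reduced because $s<p$. One of them has bidegree $(1,1)$ by Claim \ref{oneone}, and so all of them do.
\end{proof}

\subsection{The Plane}

\begin{prop}\label{plane}
There are a smooth projective surface $\hat S$, a generically Galois morphism $\rho:\hat S\to S$ with group $G$ of order $s$, and a $G$-equivariant birational morphism $\hat S\to\PP^2$, such that every $\rho^*C_y$ is the pullback of a sum of $s$ lines.
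\end{prop}
\begin{proof}
Fix a general $x_0\in S$, and consider the surface
$$
S_2=\{(x,w)\in S\times\Pc_{x_0}: x\in C_{\phi'(w)}\}.
$$
It is birational to a $\PP^1$-bundle over $\Pc_{x_0}$, and so is rational. It has degree $s<p$ over $S$. Its pullback to the normalization of $C_y$ is $\Xi_{y,x_0}$, so by Claim \ref{split} it splits completely over a general $C_y$. The same is then true of its Galois closure. Let $G$ be the Galois group, and let $\hat S$ be the minimal resolution of the normalization of $S$ in this closure.

The map $\rho$ is finite away from finitely many points of $S$, which a general $C_y$ avoids. So $\rho^*C_y$ is a sum of $|G|$ curves. By Lemma \ref{integral} and flatness, the pullback of $I$ to $\hat S\times S'$ is irreducible. Hence for generic $y$ these curves are conjugate over $\F(S')$, and they have a common numerical class $\Lambda$. Taking self-intersections gives
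$$
|G|^2\Lambda^2=|G|s.
$$
Since $|G|\geq s$ and $\Lambda^2$ is an integer, we get $|G|=s$ and $\Lambda^2=1$.

Thus $\hat S$ is birational to $S_2$ and is rational, so $\Lambda$ is a linear equivalence class. It is $G$-invariant, and it has no base points because the $C_y$ have none. As $\Lambda^2=1$, it defines an equivariant birational morphism to $\PP^2$. Finally, being a sum of $s$ members of $|\Lambda|$ is a closed condition on $\rho^*C_y$, so it holds for all $y$.
\end{proof}

\subsection{The Hermitian Curve}

\begin{proof}[Proof of Theorem \ref{main}]
The components of $\rho^*X$ that dominate $X$ have positive genus, so they map birationally to plane curves. They are permuted transitively by $G$. So they have the same degree and the same multiplicity, and their total degree is $\Lambda\cdot\rho^*X=d$.

Let $x$ be a general point of $X$, and put $y=\sigma x$. The curve $C_y$ is integral by Lemma \ref{integral}. It avoids the points over which $\rho$ is not finite, because the sections $h(-,\sigma x)$ span $V$. Let $\Lambda_1$ be one of the $s$ members of $|\Lambda|$ that make up $\rho^*C_y$. Since $\Lambda_1\cdot\rho^*L=s=C_y\cdot L$, it is integral and maps birationally to $C_y$. In particular $\hat S\to\PP^2$ is an isomorphism near $\Lambda_1$, and we may regard it as a line.

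The divisor that $\rho^*X$ cuts on this line pushes forward to $px+\sigma^2x$. It has multiplicity $1$ at the point over $\sigma^2x$, so our plane curves occur in $\rho^*X$ with multiplicity $1$. There are at most $s<p/2$ points over $x$, so the line has contact greater than $2$ at one of them. This is a general point of one of the plane curves, and at a general point a contact greater than $2$ is a power of $p$ (\cite{SV}, Corollary 1.9). So the contact is exactly $p$, and that curve has degree at least $p$. It follows that there is only one such curve, and that its degree is $p+1$. Let $Y$ be its normalization. Then $\rho:Y\to X$ is Galois with group $G$.

Using the action of $G$, we see that the tangent line at a general $P\in Y$ cuts out $pP+F(P)$, where the residual point $F(P)$ lies over $\sigma^2\rho(P)$. This defines a morphism $F:Y\to Y$ with $\rho F=\sigma^2\rho$. Since $\rho$ is separable, $F$ is purely inseparable of degree $p^2$. It therefore identifies $Y$ with its twist by the $p^2$-power map. As $Y$ has finitely many automorphisms, $F$ is the Frobenius map of a model of $Y$ over $\F_{p^2}$, and $\rho$ is defined over $\F_{p^2}$.

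The divisors $pP+F(P)$ are cut out by lines, so they are linearly equivalent, and this model is maximal. For the same reason, the space $V$ attached to it in Section 2.1 has dimension at most $3$. By Lemma \ref{basic}, the dimension is exactly $3$ and $Y\cong H$ over $\F_{p^2}$. The automorphisms of $H$ form the group $\PGU_3(p)$ and are defined over $\F_{p^2}$. Hence $X\cong H/G$ over $\F_{p^2}$, with $|G|=s<p$. The statement about superspecial curves follows from the result of Ekedahl recalled in Section 1.
\end{proof}

\begin{proof}[Proof of Corollary \ref{genera}]
By Theorem \ref{main}, it is enough to count the genera of the curves $H/G$ with $|G|=s<p$. Such an $s$ divides $(p^3+1)(p^2-1)$, so it takes $p^{o(1)}$ values. The action is tame, and a nontrivial projective transformation fixes at most $p+2$ points of $H$. So by the Riemann-Hurwitz formula, $2g-2$ lies within $p+2$ of $(p+1)(p-2)/s$. This leaves $O(p)$ values of $g$ for each $s$.
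\end{proof}

\end{document}
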